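\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Compact center foliations are uniformly compact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pairs}{\mathcal{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sep}{sep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
We show that if all leaves of an invariant center foliation of a partially hyperbolic diffeomorphism of a closed manifold are compact, then their volumes are uniformly bounded. This answers a question of Pugh. The diffeomorphism is only assumed to be $C^1$ and pointwise partially hyperbolic, the dimensions are arbitrary, and dynamical coherence is not assumed. As corollaries, Reeb stability holds at every center leaf, and compact center foliations are dynamically coherent, plaque expansive, and persistent under perturbation.
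\end{abstract}

\tableofcontents

\section{Introduction}

By Reeb's local stability theorem, a compact leaf with finite holonomy has a neighborhood filled by leaves which are finite covers of it.

Suppose that the ambient manifold and all of the leaves are compact. Epstein \cite{epstein1976} proved that every leaf then has finite holonomy if and only if the volumes of the leaves are uniformly bounded. Such foliations are called uniformly compact. For smooth foliations of codimension at most two the bound always exists \cite{epstein1972,ems}. In higher codimension it can fail, as shown by the circle foliations of Sullivan \cite{sullivan} and of Epstein and Vogt \cite{epstein-vogt}.

The failure can be seen in the limits of leaves. Lessa \cite{lessa} showed that if $x_n \to x$ in a compact foliation with smooth leaves, then any pointed Gromov-Hausdorff limit of the leaves through $x_n$ is a covering space of the leaf through $x$. When the volumes are unbounded some of these coverings are infinite.

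Can this happen to a foliation which is preserved by a transversally hyperbolic dynamical system?

Pugh asked whether a center foliation of a partially hyperbolic diffeomorphism with all leaves compact must be uniformly compact (see \cite{survey,gogolev,demartino-martinchich}, and \cite{bohnet-bonatti}, where this is stated as a conjecture). The question matters because the structure theory of these systems \cite{bohnet,bohnet-bonatti} begins with the bound on volumes.

Several cases are known. Gogolev \cite{gogolev} obtained the bound when the center is one-dimensional and the stable and unstable dimensions are at most two. For dynamically coherent diffeomorphisms, Carrasco reduced the question to the holonomy of periodic leaves \cite{carrasco} and treated foliations by circles \cite{carrasco-circles}, and De Martino and Martinchich \cite{demartino-martinchich} settled the case of a one-dimensional unstable bundle.

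We will prove in Section \ref{main} that the answer is always affirmative. Dynamical coherence, which is the existence of center-stable and center-unstable foliations, is then a consequence of the compactness of the leaves.

There are two difficulties. The first is that a long leaf can drift slowly across the leaves near it, so that it is not close to any one of them. The second is that, without coherence, the center leaf through a point in the stable manifold of another leaf might leave that manifold. Tangency alone does not prevent this, since the center bundle need not be uniquely integrable \cite{incoherent}. Nor can one compare the growth of lengths directly, since the domination between the bundles holds only pointwise.

We overcome the second difficulty by counting. If an open set of leaves converges to an attractor on which the volume is bounded, we compare the number of stable pieces and of unstable pieces that are created in $n$ steps. The comparison shows that some of the converging leaves must stay small. A dense supply of such leaves replaces coherence, and it allows us to rule out drift by considering a minimal counterexample. These two arguments are combined by an induction over attractors and repellers.

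Some ingredients have precedents. The minimal counterexample is a substitute for Epstein's hierarchy of bad sets \cite{epstein1972}, which Carrasco applied to this problem. Leaves whose iterates return to bounded volume are used in \cite{gogolev}. Our lifts of paths and our distance between parallel leaves are versions of constructions in \cite{bohnet-bonatti}, made here without finite holonomy. Lemma \ref{productbound} is modeled on the bound for the holonomy group by its stable and unstable parts \cite{carrasco}.

Section \ref{definitions} contains definitions and two examples. In Section \ref{main} we deduce the theorem from three propositions and give applications. Sections \ref{productsets} and \ref{parallel} develop the tools, and the three propositions are proved in Sections \ref{stability}, \ref{multiplicity} and \ref{counting}.

\section{Center foliations and their volume functions}\label{definitions}

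In this section we fix the setting and recall what we need about foliations by compact leaves.

\subsection{Definitions}

A $C^1$ diffeomorphism $f$ of a closed manifold $M$ is partially hyperbolic if there are a continuous invariant splitting $TM = E^s \oplus E^c \oplus E^u$ into non-zero subbundles and an integer $n \ge 1$ such that
\[|Df^n v^s| < \min(1,|Df^n v^c|), \qquad |Df^n v^u| > \max(1,|Df^n v^c|)\]
whenever $v^s,v^c,v^u$ are unit vectors of the three bundles at the same point.

The bundles $E^s$ and $E^u$ are tangent to invariant foliations $W^s$ and $W^u$ \cite{hps}. Distances inside their leaves are called stable and unstable distances, and $W^s_t(x)$, $W^u_t(x)$ denote the corresponding closed balls.

A center foliation is an $f$-invariant continuous foliation $\F$ whose leaves are $C^1$ and tangent to $E^c$. Throughout the article we fix one, and we assume that all of its leaves are compact. The word `leaf' alone refers to $\F$. We write $L_x$ for the leaf through $x$ and $\vol(x)$ for its volume. A set is saturated if it is a union of leaves.

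We say that a compact saturated set $Z$ is \emph{stable} if $x \mapsto L_x$ is continuous on $Z$ for the Hausdorff distance.

The following facts are standard. The main ones are due to Epstein \cite{epstein1972,epstein1976}, and they are stated in our regularity in \cite[Section 2]{carrasco}.
\begin{itemize}
\item[(V1)] The function $\vol$ is lower semicontinuous. The volume and the intrinsic diameter of a leaf are each bounded in terms of the other. The ratio $\vol \circ f/\vol$ is bounded away from $0$ and $\infty$.
\item[(V2)] A compact saturated set on which $\vol$ is bounded is stable. This applies to $\{\vol \le K\}$ for every $K$.
\item[(V3)] If $X$ is compact and saturated, the set $G(X)$ of continuity points of $\vol|_X$ is the union of the leaves with trivial holonomy in $X$. It is open and dense in $X$, and its leaves are the fibers of a locally trivial fibration.
\end{itemize}

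We choose a smooth metric in which the three bundles are almost orthogonal, and we then replace $f$ by an iterate so that
\[\|Df|_{E^s}\| \le 1/10, \qquad \|Df^{-1}|_{E^u}\| \le 1/10.\]
Let $\lambda \ge 10$ be a Lipschitz constant for $f^{\pm 1}$. We fix $r_0 < 1/100$ so small that at this scale the leaves of the three foliations are graphs of slope at most $1/100$ in exponential coordinates. We put $r_1 = r_0/(100\lambda)^2$.

If $r_0$ is small enough, any two points with $d(x,y) \le r_0$ are joined by a path with three legs, one in a leaf of each foliation, each of length at most $3d(x,y)$. The order of the legs can be prescribed, and we will speak of an $(s,u,c)$-path, and so on. Indeed, following three legs with given initial vectors defines a continuous map on a ball of $T_xM$ which differs from $\exp_x(v)$ by $o(|v|)$, so Brouwer's theorem applies. We do not need such paths to be unique.

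\subsection{Example: exceptional leaves}

Let $M$ be the quotient of $\mathbb{T}^2 \times \R$ by $(x,t) \mapsto (-x,t+1)$, and let $f(x,t) = (Ax,t)$ where $A$ is a hyperbolic automorphism (compare \cite{bonatti-wilkinson}). The center leaves are circles of length $2$, except for four circles of length $1$. So the volume function of a compact center foliation need not be continuous, and the holonomy need not be trivial.

\subsection{Example: a stable set with unbounded volume}\label{stableexample}

Foliate $S^1 \times \mathbb{C}$ by the curves $\tau \mapsto (e^{i\tau}, e^{i|z|\tau}z)$. The union of the leaves with $|z| \in \{0,1,1/2,1/3,\ldots\}$ is compact and stable, and all of its leaves are circles, but their lengths are unbounded.

This cannot occur when the stable set is a manifold \cite{epstein1976}. However, our induction passes through sets which are not manifolds, so we will prove stability and the bound on volume in two separate steps.

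\section{Uniform compactness}\label{main}

In this section we state our theorem, deduce it from three propositions proved later, and discuss some consequences.

\subsection{The main theorem}

\begin{theorem}[Uniform compactness]\label{maintheorem}
Let $\F$ be an invariant center foliation of a partially hyperbolic $C^1$ diffeomorphism of a closed manifold. If all leaves of $\F$ are compact, then their volumes are uniformly bounded.
\end{theorem}

The proof is an induction over the following class of sets. A \emph{product set} is a non-empty compact invariant saturated set $X$ such that
\[W^s_{r_1}(x) \cap W^u_{r_1}(y) \subset X \qquad \text{for all } x,y \in X.\]
For example, $M$ is a product set. When a product set $X$ is given, `open' and `dense' refer to its relative topology.

A non-empty compact invariant saturated subset $A \subset X$ is \emph{attracting} if $W^u(a) \cap X \subset A$ for all $a \in A$. It is \emph{repelling} if it is attracting for $f^{-1}$. In both cases $A$ is again a product set.

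Given a non-empty open saturated set $O \subset G(X)$, consider all limits of sequences $f^{n_j}(p_j)$ where $n_j \to +\infty$ and the points $p_j$ stay in a compact subset of $O$. Let $A(O)$ be the closure of the set of these limits. It is an attracting set (Lemma \ref{limitsets}). We say that $X$ is \emph{forward transitive} if $A(O) = X$ for every such $O$.

Finally, let $\pairs^s(X)$ be the space of pairs $(y,y')$ of points of $X$ on the same stable leaf and at stable distance less than $r_1/2$. We say that such a pair is \emph{bounded} if
\[\liminf_{n \to +\infty}\ \bigl(\vol(f^n y) + \vol(f^n y')\bigr) < \infty.\]
The space $\pairs^u(X)$ and its bounded pairs are defined in the same way using $f^{-1}$.

\begin{proposition}[Criterion for stability]\label{stabilityprop}
Let $X$ be a product set. If bounded pairs are dense in $\pairs^s(X)$ and in $\pairs^u(X)$, then $X$ is stable.
\end{proposition}

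\begin{proposition}[From stability to bounded volume]\label{volumeprop}
Let $X$ be a stable product set. If $\vol$ is bounded on each proper attracting or repelling subset of $X$, then it is bounded on $X$.
\end{proposition}

\begin{proposition}[Leaves in the basin of an attractor]\label{countingprop}
Let $X$ be a product set and $O \subset G(X)$ a non-empty open saturated set such that $\vol$ is bounded on $A(O)$. Then $O$ contains a non-empty open set of points $x$ with $\sup_{n \ge 0}\vol(f^n x) < \infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Suppose that $\vol$ is unbounded on $M$. One cannot pass to proper attracting or repelling subsets infinitely many times (Lemma \ref{basin}). Hence there is a product set $X$ on which $\vol$ is unbounded, while it is bounded on each proper attracting or repelling subset of $X$.

We claim that bounded pairs are dense in $\pairs^s(X)$. We will use that both projections $\pairs^s(X) \to X$ are open (Lemma \ref{openness}), so that preimages of dense sets are dense.

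Suppose first that $X$ is forward transitive. Take a non-empty open saturated set whose closure is contained in $G(X)$. By Lemma \ref{limitsets} a dense set of points $y$ visit it at arbitrarily large positive times. Since $\vol|_X$ is bounded on a neighborhood of its closure, every pair $(y,y') \in \pairs^s(X)$ with such a $y$ is bounded.

Suppose now that $X$ is not forward transitive. By Lemma \ref{limitsets} every non-empty open saturated set contains an $O$ with $A(O) \neq X$, and $\vol$ is bounded on $A(O)$ by our choice of $X$. Proposition \ref{countingprop} shows that $\sup_{n \ge 0}\vol(f^n x) < \infty$ on an open saturated set which meets every non-empty open saturated set, and which is therefore dense. The pairs with both entries in this set are bounded and dense.

This proves the claim, and the same argument for $f^{-1}$ applies to $\pairs^u(X)$. By Proposition \ref{stabilityprop} the set $X$ is stable. By Proposition \ref{volumeprop} the volume is bounded on $X$, which is a contradiction.
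\end{proof}

\subsection{Applications to Reeb stability and structural stability}

In the following corollaries $f$ and $\F$ are as in Theorem \ref{maintheorem}. The first one follows from Epstein's results \cite[Section 4]{epstein1976}.

\begin{corollary}[Reeb stability]
Every leaf of $\F$ has finite holonomy and a saturated neighborhood consisting of finite covers of it. The leaf space $M/\F$ is Hausdorff.
\end{corollary}

In particular the foliations of Sullivan and of Epstein and Vogt are not invariant center foliations of any partially hyperbolic diffeomorphism.

Bohnet and Bonatti \cite{bohnet-bonatti} proved that a uniformly compact center foliation is dynamically coherent and plaque expansive, and that the induced map on the leaf space has the shadowing property. Plaque expansive center foliations are structurally stable by \cite[Theorem 7.1]{hps}. We obtain the following.

\begin{corollary}[Coherence and persistence]
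The pair $(f,\F)$ is dynamically coherent and plaque expansive, and the map induced on $M/\F$ has the shadowing property. Every diffeomorphism which is $C^1$ close to $f$ has a compact center foliation and is leaf conjugate to $f$.
\end{corollary}

Thus having a compact center foliation is a $C^1$ open property. The classification in codimension one, due to Bohnet \cite{bohnet} and extended in \cite[Corollary 1.2]{demartino-martinchich}, also loses its remaining hypothesis.

\begin{corollary}
If $\dim E^u = 1$ then, after possibly passing to a double cover, the map induced on $M/\F$ is conjugate to a hyperbolic automorphism of a torus.
\end{corollary}

Pugh also asked whether, in all dimensions, a finite cover of $f$ fibers over an Anosov diffeomorphism. We do not address that question.

\section{Product sets}\label{productsets}

In this section we prove the elementary facts about a product set $X$ which were used above. Each has a counterpart for $f^{-1}$.

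\begin{lemma}\label{basin}
If $A \subset X$ is attracting and $x \in X$ satisfies $t = d(x,A) \le r_1/3$, then $x \in W^s_{3t}(a)$ for some $a \in A$. There is no infinite strictly decreasing sequence of product sets each of which is attracting or repelling in the previous one.
\end{lemma}
\begin{proof}
Join $x$ to a nearest point of $A$ by an $(s,u,c)$-path. The end $a$ of the first leg lies in $W^s_{3t}(x)$ and in the local unstable leaf of a point of $A$. So it belongs to $X$, and hence to $A$.

If all of $X$ is within $r_1/3$ of $A$, it follows that $X = f^n(X)$ converges to $A$, so $X = A$. Therefore in a sequence $X_j$ as in the statement there are points $x_j \in X_j$ with $d(x_j,X_{j+1}) > r_1/3$. Compactness allows only finitely many of them.
\end{proof}

\begin{lemma}\label{openness}
Both projections $\pairs^s(X) \to X$ are open.
\end{lemma}
\begin{proof}
Let $(y,y') \in \pairs^s(X)$ and let $y_j \to y$ in $X$. By continuity of $W^s$ there are points $y_j'' \to y'$ whose stable distance to $y_j$ tends to that between $y$ and $y'$. Join $y_j''$ to $y'$ by an $(s,u,c)$-path and let $y_j'$ be the end of the first leg. Then $y_j' \to y'$, and $(y_j,y_j') \in \pairs^s(X)$ for large $j$ because $X$ is a product set. The other projection is symmetric.
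\end{proof}

\begin{lemma}\label{limitsets}
Each set $A(O)$ is attracting. If $X$ is forward transitive and $O_0$ is a non-empty open saturated set, then a dense set of points visit $O_0$ at arbitrarily large positive times. If $X$ is not forward transitive, then every non-empty open saturated set contains an $O$ with $A(O) \neq X$.
\end{lemma}
\begin{proof}
The set $A(O)$ is non-empty, compact and invariant. It is saturated because, by (V3), the saturation of a compact subset of $O$ is compact.

Let $a \in A(O)$ and $b \in W^u(a) \cap X$. By invariance we may assume $(a,b) \in \pairs^u(X)$. Let $B$ be a neighborhood of $b$. By Lemma \ref{openness} every point of $X$ near $a$ has a point of $B$ in its local unstable leaf. Hence there are $n_j \to +\infty$, points $p_j$ in a compact subset of $O$, and points $b_j \in B \cap W^u_{r_1}(f^{n_j}p_j)$. As $d(f^{-n_j}b_j,p_j) \to 0$, the points $f^{-n_j}b_j$ eventually stay in a compact subset of $O$. So $\overline{B}$ meets $A(O)$, and therefore $b \in A(O)$.

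Suppose that $X$ is forward transitive. For each $m$, the points which visit $O_0$ at some time $n \ge m$ form an open saturated set. It meets every non-empty open saturated $O \subset G(X)$, so it is dense. Baire's theorem gives the second claim.

Finally suppose $A(O_1) \neq X$, and let $O_2 \subset G(X)$ be non-empty, open and saturated. If $A(O_2) \neq X$ we take $O = O_2$. Otherwise $O = O_2 \cap f^{-n}(O_1)$ is non-empty for some $n$, and $A(O) \subset A(O_1)$.
\end{proof}

\section{Parallel leaves}\label{parallel}

In this section we measure how far apart two leaves get when one follows them along paths, and how this changes under iteration. Nothing here depends on a bound for the volumes.

\subsection{Offsets and lifts}

We write $x \sim y$, and say that $x$ and $y$ are on the same plaque, if they are on the same leaf at intrinsic distance at most $r_0$. This distance is then at most $2d(x,y)$. So the relation is transitive among points of a ball of radius $r_0/10$, and it is preserved by $f^{\pm1}$ when $d(x,y) \le r_0/(10\lambda)$.

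If $d(x,y) \le r_0/10$, there is a unique small vector $w = w^s + w^u \in E^s_x \oplus E^u_x$ such that $\exp_x(w) \sim y$. It depends continuously on $(x,y)$, and it depends on $y$ only through its plaque. We define the \emph{offsets}
\[s(x,y) = |w^s|, \qquad u(x,y) = |w^u|, \qquad e(x,y) = \max\bigl(s(x,y),u(x,y)\bigr).\]
Notice that $e(x,y) \le 2d(x,y)$ and $|w| \le 2e(x,y)$.

\begin{lemma}\label{firstorder}
For points at mutual distances $O(t)$, the following hold up to errors which are $o(t)$, uniformly on $M$, as $t \to 0$.
\begin{enumerate}
\item The functions $s$ and $u$ are symmetric and satisfy the triangle inequality.
\item $s(fx,fy) \le s(x,y)/10$ and $u(f^{-1}x,f^{-1}y) \le u(x,y)/10$.
\item If $y$ is on the local stable or unstable leaf of $x$, then $e(x,y)$ is their distance along that leaf.
\end{enumerate}
\end{lemma}
\begin{proof}
Since the leaves are tangent to the continuous bundle $E^c$, the vector $w$ differs by $o(t)$ from the $E^s \oplus E^u$ component of $\exp_x^{-1}(y)$. The claims now follow from the uniform continuity of the splitting and of $Df$.
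\end{proof}

A \emph{center path} is a continuous map from $[0,1]$ into a leaf. Let $\alpha$ be a center path starting at $x$, and let $d(x,y) \le r_0/100$. The \emph{lift} of $\alpha$ through $y$ is the center path
\[\beta(\tau) = \exp_{\alpha(\tau)} w(\tau), \qquad w(\tau) \in E^s \oplus E^u, \qquad \beta(0) \sim y.\]
It is unique, and we continue it as long as $|w(\tau)| \le r_0/20$. Its offsets are $s(\tau) = s(\alpha(\tau),\beta(\tau))$ and $u(\tau) = u(\alpha(\tau),\beta(\tau))$. We put
\[\sep(\alpha,y) = \max_\tau \max\bigl(s(\tau),u(\tau)\bigr), \qquad h_\alpha(y) = \beta(1),\]
with $\sep(\alpha,y) = \infty$ if the lift stops before $\tau = 1$. Only small values of $\sep$ will matter.

We will use three properties of lifts.
\begin{itemize}
\item[(L1)] Call a center path $\beta'$ a \emph{companion} of $\alpha$ if it is uniformly within $r_0/100$ of $\alpha$. If $\beta'$ is a companion with $\beta'(0) \sim y$, then the lift $\beta$ exists and $\beta(\tau) \sim \beta'(\tau)$ for all $\tau$, since the set of such $\tau$ is open and closed. So offsets may be computed with any companion.
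\item[(L2)] If $d(x,y)$ and $\sep(\alpha,y)$ are at most $r_1$, then $f\beta$ is a companion of $f\alpha$. Hence $h_{f\alpha}(fy) \sim f(h_\alpha(y))$, and likewise for $f^{-1}$.
\item[(L3)] If $x_j \to x$, every center path from $x$ is a uniform limit of center paths from $x_j$. This is uniform over all center paths of bounded length. Offsets depend continuously on $(\alpha,y)$.
\end{itemize}

\subsection{The distance between parallel leaves}

Define
\[D(x,y) = \sup\{\sep(\alpha,y) : \alpha \text{ is a center path starting at } x\}.\]
We say that $(x,y)$ is \emph{parallel} if $d(x,y)$ and $D(x,y)$ are at most $r_1$.

By concatenating and reversing paths one sees that $D$ is invariant under holonomy:
\[D(\alpha(1),h_\alpha(y)) = D(x,y) \qquad \text{when } (x,y) \text{ is parallel and } \alpha(0) = x.\]
In particular $D$ does not change when $x$ or $y$ slides along its plaque.

\begin{lemma}\label{distance}
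For small $t$, and for points within $r_1$ of each other, the following hold.
\begin{enumerate}
\item If $D(x,y), D(y,z) \le t$, then $D(y,x) \le t + o(t)$ and $D(x,z) \le 2t + o(t)$.
\item If $D(f^ix,f^iy) \le t$ for $i = -1,0,1$, then $D(x,y) \le t/2$.
\item If $x_j \to x$, then $D(x_j,x) \to 0$ if and only if $L_{x_j} \to L_x$ in the Hausdorff distance. Hence a compact saturated set $Z$ is stable if and only if $D(x,y) \to 0$ uniformly as $d(x,y) \to 0$ in $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta$ be a center path from $y$ and $\alpha$ its lift through $x$. On any initial interval where $e(\beta,\alpha) \le 2t$, the path $\beta$ is a companion of $\alpha$. So there $e(\alpha,\beta) \le t$, and $e(\beta,\alpha) \le t + o(t)$ by Lemma \ref{firstorder}. By continuity this holds on all of $[0,1]$, which bounds $D(y,x)$. To bound $D(x,z)$, lift a path from $x$ through $y$, lift the result through $z$, and use (L1) and Lemma \ref{firstorder}.

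For the second claim, (L2) and Lemma \ref{firstorder} give $s(\tau), u(\tau) \le t/10 + o(t)$ along any lift. The first bound comes from $i = -1$ and the second from $i = 1$.

For the third, recall that every point of $L_x$ is a limit of points of $L_{x_j}$. So $D(x_j,x) \to 0$ implies $L_{x_j} \to L_x$. Conversely, suppose that $L_{x_j}$ is within $\epsilon_j \to 0$ of $L_x$. Since $L_x$ is compact and embedded, there is $\epsilon > 0$ such that any two points of $L_x$ at distance at most $4\epsilon$ are on the same plaque. Lift a center path from $x_j$ through $x$. Whenever the offsets are at most $\epsilon$, the lift is on the plaque of a nearest point of $L_x$, so they are at most $2\epsilon_j$. By continuity $D(x_j,x) \le 2\epsilon_j$ for large $j$. The last assertion follows by compactness and the first claim.
\end{proof}

The two points of a parallel pair may separate along the center direction under iteration. To compensate for this, we alternately apply $f$ and slide the points along their plaques until they are close again. We let $D_j(x,y)$ be the value of $D$ after $j$ such steps, using $f^{-1}$ when $j < 0$. It is defined as long as the previous pairs are parallel.

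By (L2), pairs which are related by holonomy have images which are related by holonomy. Therefore $D_j$ does not depend on how we slide, and it is itself invariant under holonomy. No sliding is needed while the orbits of $x$ and $y$ stay within $r_1$ of each other. The first claim of Lemma \ref{distance} applies to each $D_j$, since three close points can be slid together. Applying the second claim to $\sup_j D_j$ we obtain that, for small $t$,
\begin{equation}\label{expansive}
D_j(x,y) \le t \text{ for all } j \in \Z \quad \Longrightarrow \quad x \sim y.
\end{equation}

\subsection{Escaping paths}

\begin{lemma}\label{transport}
Let $g$ be $f$, $f^{-1}$, or the identity. Suppose that $d(\alpha(0),y) \le r_1$, that the lift $\beta$ of $\alpha$ through $y$ has offsets at most $t$, and that $(gy,y')$ is parallel with $D(gy,y') \le \eta \le t$. If $t$ is small, the lift of $g\alpha$ through $y'$ exists, and its offsets differ from $s(g\alpha,g\beta)$ and $u(g\alpha,g\beta)$ by at most $\eta + o(t)$.
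\end{lemma}
\begin{proof}
The lift of $g\beta$ through $y'$ has offsets at most $\eta$, and it is a companion of $g\alpha$. Apply Lemma \ref{firstorder}.
\end{proof}

For $g = f$ the new offsets $s',u'$ thus satisfy
\begin{equation}\label{step}
s' \le s/10 + \eta + o(t), \qquad u' \ge 10u - \eta - o(t).
\end{equation}
For $g = f^{-1}$ the roles of $s$ and $u$ are exchanged.

We say that $\alpha$ \emph{escapes from $y$ along $E^u$} at scale $t$ if its lift through $y$ is defined on some interval $[0,\tau_0]$ on which $s, u < 2t$, and $u(\tau_0) > t$. Escape along $E^s$ is defined symmetrically. These are open conditions on $(\alpha,y)$. If $e(\alpha(0),y) \le t < \sep(\alpha,y)$, then one of them holds: take $\tau_0$ just after the first moment at which an offset exceeds $t$.

\begin{lemma}[Persistence of escape]\label{persistence}
Let $t$ be small, let $\alpha$ be a center path from $x$, and let $y_k$ be points, indexed by an interval $I$ of integers, such that
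\[d(f^kx,y_k) \le t/10, \qquad D(f^{\pm1}y_k,y_{k\pm1}) \le t/10.\]
\begin{enumerate}
\item If $f^k\alpha$ escapes from $y_k$ along $E^u$ at scale $t$ for some $k$, then it does so for all larger $k \in I$. The same holds for $E^s$ and smaller $k$.
\item If $I$ is finite and $\sep(f^k\alpha,y_k) \le t$ at both ends of $I$, then this holds for all $k \in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply \eqref{step} on $[0,\tau_0]$. We get $s' < 2t$ on this interval and $u'(\tau_0) > t$. Shortening the interval, we also have $u' < 2t$ on it. This proves the first claim by induction, and the second follows from the first.
\end{proof}

From now on we fix $r > 0$ with $100\lambda r \le r_1$, so small that the statements of this section apply for all $t \le 100\lambda r$, with their errors $o(t)$ bounded by $t/100$.

\section{A criterion for stability}\label{stability}

In this section we prove Proposition \ref{stabilityprop}. We assume throughout that $X$ satisfies its hypothesis, and escape always refers to the scale $r$.

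The hypothesis enters only through the following lemma and its counterpart for $f^{-1}$.

\begin{lemma}\label{noescape}
If $y,y' \in X$ and $y' \in W^s_{r/20}(y)$, then no center path from $y'$ escapes from $y$ along $E^u$.
\end{lemma}
\begin{proof}
Suppose that one does. Since escape is an open condition, we may assume by (L3) that $(y,y')$ is a bounded pair at stable distance less than $r/10$. By (V2) and Lemma \ref{distance} there is $n > 0$ with $D(f^ny',f^ny) < r$. This contradicts Lemma \ref{persistence}.
\end{proof}

\subsection{Leaves which stay near a stable set}

Fix a non-empty compact invariant saturated set $Y \subset X$ which is stable.

There is $\ell > 0$ with the following property:
\begin{equation}\label{confined}
\begin{array}{l}
\text{if $L_x$ is in the $\ell$-neighborhood of a single leaf of $Y$,}\\
\text{and $y \in Y$ satisfies $d(x,y) \le \ell$, then $D(x,y) \le r$.}
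\end{array}
\end{equation}
Otherwise there would be counterexamples $(x_j,y_j)$ with $\ell \to 0$, and with both points converging to some $y \in Y$. By stability of $Y$, both $L_{x_j}$ and $L_{y_j}$ would converge to $L_y$. Lemma \ref{distance} would then give $D(x_j,y_j) \to 0$.

For $\delta \le \ell$ let $N = \{x \in X : d(x,Y) \le \delta\}$, and for $x \in N$ let $\pi x$ be a nearest point of $Y$. If $\alpha$ is a center path from $x \in N$, we abbreviate $\sep(\alpha,\pi x)$ to $\sep\alpha$.

We denote by $\eta$ any positive quantity which tends to $0$ with $\delta$ and depends otherwise only on $Y$ and $r$. For example, stability of $Y$ gives
\[D(f^{\pm1}\pi x, \pi f^{\pm1}x) \le \eta \qquad \text{whenever } x, f^{\pm1}x \in N.\]
So, for small $\delta$, Lemma \ref{persistence} applies with $y_k = \pi f^kx$ to any orbit segment in $N$.

\begin{lemma}\label{nodrift}
Suppose that $\delta$ is small. If $L$ is a leaf with $f^n(L) \subset N$ for all $n \ge 0$, then for all large $n$ the leaf $f^n(L)$ is within $\ell/2$ of a single leaf of $Y$.
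\end{lemma}
\begin{proof}
We first claim that, if the forward orbit of $x$ lies in $N$, then no center path from $x$ escapes from $\pi x$ along $E^u$.

Suppose that one does. For large $m$, join $f^mx$ to $\pi f^mx$ by a $(u,s,c)$-path. This gives points
\[z \in W^u_{3\delta}(f^mx) \cap W^s_{3\delta}(y), \qquad y \sim \pi f^mx.\]
Here $y \in Y$, and $z \in X$ because $X$ is a product set. The point $x' = f^{-m}z$ tends to $x$ as $m \to \infty$. So, for large $m$, some center path $\alpha'$ from $x'$ escapes from $\pi x$ along $E^u$. For $0 \le k \le m$ we have $d(f^kx',\pi f^kx) \le 4\delta$. By Lemma \ref{persistence} the path $f^m\alpha'$, which starts at $z$, escapes from $y$ along $E^u$. This contradicts Lemma \ref{noescape} and proves the claim.

Now let $\alpha$ be a center path in $L$ with $\sep\alpha \le r$. By \eqref{step} the stable offset of $f\alpha$ is less than $r$. By the claim its unstable offset is at most $r$. Hence $\sep f^n\alpha \le r$ for all $n \ge 0$.

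Define
\[\mu(R) = \limsup_{n \to +\infty}\ \sup\{\sep f^n\alpha : \alpha \text{ is a path in $L$ of length at most } R\}.\]
We have just shown that $\mu(r/10) \le r$.

Suppose $\mu(R) \le r$, and let $t = \max(2\mu(R),\eta)$. For large $n$, Lemma \ref{transport} bounds the stable offsets at time $n$ using time $n-1$, and the unstable offsets at time $n$ using time $n+1$. It gives $\mu(R) \le t/5 + \eta$, and therefore $\mu(R) \le 2\eta$.

Next, cut a path $\alpha$ of length at most $2R$ into paths $\alpha_1,\alpha_2$ of length at most $R$. For large $n$ the lift of $f^n\alpha_1$ ends at a point $y \in Y$ within $\eta$ of $z = f^n\alpha_2(0)$. By stability of $Y$ we have $D(\pi z,y) \le \eta$. Lemma \ref{transport}, with $g$ the identity, gives $\sep(f^n\alpha_2,y) \le \eta$. Hence $\mu(2R) \le \eta \le r$.

The quantities $\eta$ in these two steps do not depend on $R$ or $L$. So by induction $\mu(R) \le \eta$ for all $R$. Take $R$ larger than the diameter of $L$, and consider the paths from a fixed point $x \in L$. We find that, for large $n$, the leaf $f^n(L)$ is within $3\eta$ of the leaf through $\pi f^nx$. This is less than $\ell/2$ if $\delta$ is small.
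\end{proof}

\begin{lemma}\label{extension}
Suppose that $\delta$ is small. Let $Z \subset X$ be compact, invariant and saturated, and assume that the leaves of $Z$ which are not contained in $N$ have bounded volume. Then $Z$ is stable.
\end{lemma}
\begin{proof}
Let $x_j \in Z$ be a sequence with $\vol(x_j) \to \infty$, so that $L_{x_j} \subset N$ for large $j$. We claim that $D(x_j,\pi x_j) \le r$ for large $j$. It is enough to prove this along a subsequence of any given subsequence.

Let $[a_j,b_j]$ be the maximal interval of integers containing $0$ during which the iterates of $L_{x_j}$ are contained in $N$. We look for a time in $[a_j,0]$ at which the iterate is within $\ell$ of a single leaf of $Y$.

If $a_j = -\infty$, Lemma \ref{nodrift} for $f^{-1}$ provides one. If the $a_j$ are finite, then $\vol(f^{a_j}x_j)$ is bounded by hypothesis and (V1), and hence $a_j \to -\infty$. By (V2) we may assume that the leaves $f^{a_j}(L_{x_j})$ converge to a leaf $L$. All forward iterates of $L$ are contained in $N$. By Lemma \ref{nodrift} some $f^{n}(L)$ is within $\ell/2$ of a single leaf of $Y$. So $a_j + n$ is a time as required when $j$ is large.

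There is a similar time in $[0,b_j]$. At these two times $D(f^kx_j,\pi f^kx_j) \le r$ by \eqref{confined}. The second part of Lemma \ref{persistence} proves the claim.

Now let $x_j \to z$ be any convergent sequence in $Z$. If $\vol(x_j)$ is bounded, then $D(x_j,z) \to 0$. If $\vol(x_j) \to \infty$, pass to a subsequence such that $\pi x_j \to y \in Y$. The claim and the stability of $Y$ give $D(x_j,y) \le 3r$ for large $j$. Hence $D(z,y) \le 3r$ by (L3), and so $D(x_j,z) \le 7r$ for large $j$.

It follows that
\[\kappa = \limsup_{d(x,y) \to 0,\ x,y \in Z} D(x,y) \le 15r.\]
If $\kappa > 0$, the second part of Lemma \ref{distance} with $t = 3\kappa/2$ gives $\kappa \le 3\kappa/4$. So $\kappa = 0$ and $Z$ is stable.
\end{proof}

\subsection{A minimal counterexample}

\begin{proof}[Proof of Proposition \ref{stabilityprop}]
Suppose that $X$ is not stable, and consider the family of its compact invariant saturated subsets which are not stable.

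The intersection $Y$ of a chain in this family is again in the family. Indeed, $Y$ is non-empty, and if it were stable then some member of the chain would be contained in the set $N$ of Lemma \ref{extension}, and would be stable too. By Zorn's lemma the family has a minimal element $Z$.

Let $Y$ be the set of points of $Z$ at which $\vol|_Z$ is not locally bounded. It is compact, invariant and saturated. It is non-empty by (V2), and different from $Z$ by (V3). So $Y$ is stable. Since $\vol$ is bounded on the compact set $\{z \in Z : d(z,Y) \ge \delta\}$, Lemma \ref{extension} shows that $Z$ is stable, a contradiction.
\end{proof}

\section{Bounds on the number of sheets}\label{multiplicity}

In this section we prove Proposition \ref{volumeprop}, which excludes the behavior of Example \ref{stableexample}. We start with two pigeonhole arguments. The first will be used again in Section \ref{counting}.

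Given $K$, we denote by $m(K)$ an integer such that every leaf of volume at most $K$ is covered by $m(K)$ intrinsic balls of radius $r/10$.

\subsection{Two pigeonhole lemmas}

\begin{lemma}\label{staysbounded}
For each $K$ there is $K'$ with the following property. Suppose that $x \in W^s_{r/10}(a)$, $D(a,x) \le r$, $\vol(x) \le K$, and $\vol(f^na) \le K$ for all $n \ge 0$. Then $\vol(f^nx) \le K'$ for all $n \ge 0$.
\end{lemma}
\begin{proof}
Let $m = m(K)$. By (L3) there is $n_0$, depending only on $K$, such that for $n \ge n_0$ every center path from $f^nx$ of length at most $m^2+1$ is within $r/10$ of a center path from $f^na$. By (V1) it suffices to bound the diameter of $f^n(L_x)$ for $n \ge n_0$.

Suppose that this diameter is at least $2m^2$. Then there are $m^2+1$ points of $f^n(L_x)$, at mutual intrinsic distances at least $1$, which are joined to $f^nx$ by paths of length at most $m^2+1$. Follow these paths in $f^n(L_a)$. At least $m+1$ of the resulting paths end in the same ball of radius $r/10$, and we prolong them to its center.

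We obtain center paths $\beta_0,\ldots,\beta_m$ from $f^na$ to one and the same point. They satisfy $\sep(\beta_i,f^nx) \le r$, and their lifts through $f^nx$ end on pairwise different plaques.

Since $D(a,x) \le r$, Lemma \ref{persistence} gives $\sep(f^{k-n}\beta_i,f^kx) \le r$ for $0 \le k \le n$. The leaf $L_x$ is covered by $m$ small balls, so at time $k = 0$ two of the lifts end on the same plaque. By (L2) the same two lifts end on the same plaque at time $n$, a contradiction.
\end{proof}

\begin{lemma}\label{productbound}
Let $X$ be a stable product set, and let $\delta \le r$ be such that $D \le r$ for all pairs of points of $X$ at distance at most $\delta$. For each $k \ge 0$ and $K$ there is $K'$ such that $\vol(x) \le K'$ whenever $x,a,b \in X$ satisfy
\[f^kx \in W^s_\delta(a), \qquad f^{-k}x \in W^u_\delta(b), \qquad \vol(a),\vol(b) \le K.\]
\end{lemma}
\begin{proof}
For each $z \in L_x$ choose a center path $\alpha$ from $x$ to $z$, and put
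\[a_z = h_{f^k\alpha}(a) \in L_a, \qquad b_z = h_{f^{-k}\alpha}(b) \in L_b.\]
By invariance of $D_j$ under holonomy, $D_j(f^kz,a_z) \le r$ for $j \ge 0$, and $D_j(f^{-k}z,b_z) \le r$ for $j \le 0$.

Suppose that the diameter of $L_x$ is large in terms of $k$, $K$ and $\delta$. By the pigeonhole principle there are $z,z' \in L_x$, at intrinsic distance at least $1$, such that
\[a_z \sim a_{z'}, \qquad b_z \sim b_{z'}, \qquad d(f^jz,f^jz') \le \delta \quad \text{for } |j| \le k.\]
Then $D_j(z,z') \le r$ for $|j| \le k$. Comparing both points with $a_z$, Lemma \ref{distance} gives $D_j(z,z') \le 3r$ for $j \ge k$. Comparing with $b_z$ gives the same for $j \le -k$. By \eqref{expansive} we get $z \sim z'$, a contradiction.
\end{proof}

\subsection{The volume on a stable product set}

\begin{proof}[Proof of Proposition \ref{volumeprop}]
Take $\delta \le r/10$ as in Lemma \ref{productbound}. We distinguish two cases.

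Suppose first that $X$ has no proper attracting or repelling subsets. Then it is forward transitive for both $f$ and $f^{-1}$. Take non-empty open saturated sets $O_0, O_1$ such that $\overline{O_0} \subset O_1$ and $\vol$ is bounded on $O_1$. By Lemma \ref{limitsets} there is a finite $\delta/3$-dense set of points $p_i \in X$, and there are times $k_i$, as large as we wish, with $f^{k_i}p_i \in O_0$.

Given $x \in X$, join it to a nearby $p_i$ by a $(u,s,c)$-path, and let $b \in W^u_\delta(x) \cap X$ be the end of the first leg. The point $f^{k_i}b$ is within $10^{-k_i}$ of the leaf through $f^{k_i}p_i$. So it lies in $O_1$ if the $k_i$ were chosen large enough. Hence $\vol(b)$ is bounded independently of $x$. In the same way there is $a \in W^s_\delta(x) \cap X$ with uniformly bounded volume. Lemma \ref{productbound} with $k = 0$ now bounds $\vol(x)$.

In the second case we may assume, replacing $f$ by $f^{-1}$ if necessary, that $X$ has a proper attracting subset $A$. Let $B$ be the set of points of $X$ whose forward orbit converges to $A$, and let $A^* = X \setminus B$.

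By Lemma \ref{basin} the set $B$ is open, it consists of the points of $X$ on stable leaves of points of $A$, and the convergence is uniform on its compact subsets. In particular $B \neq X$. By stability, $B$ is saturated. Hence $A^*$ is a proper repelling subset of $X$. By hypothesis $\vol$ is bounded on $A \cup A^*$.

The backward orbit of any $x \in X \setminus A$ converges to $A^*$. Otherwise it would accumulate on a point of $B$, and so it would come within $r_1/3$ of $A$ at arbitrarily negative times. Lemma \ref{basin} would then give $x \in A$.

Choose $\epsilon \le \delta/3$ with $(\lambda+1)\epsilon < d(A,A^*)$, and let
\[\Phi = \{x \in X : d(x,A \cup A^*) \ge \epsilon\}.\]
This set is compact, so there is $k$ such that $f^k(\Phi)$ is within $\epsilon$ of $A$ and $f^{-k}(\Phi)$ is within $\epsilon$ of $A^*$. By Lemmas \ref{basin} and \ref{productbound} the volume is bounded on $\Phi$.

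Let $x \in X \setminus A$ be at distance less than $\epsilon$ from $A$. Go back along its orbit as far as possible while staying in this neighborhood of $A$, and call the point reached $x'$. Then $f^{-1}x' \in \Phi$, so $\vol(x')$ is uniformly bounded. Moreover $x' \in W^s_\delta(a)$ for some $a \in A$, and $D(a,x') \le r$. Lemma \ref{staysbounded} bounds $\vol(x)$. The points near $A^*$ are treated in the same way using $f^{-1}$.
\end{proof}

\section{Counting in the basin of an attractor}\label{counting}

In this section we prove Proposition \ref{countingprop}. We fix $X$ and $O$ as in its statement and write $A = A(O)$.

The idea is as follows. Since the leaves of $A$ have bounded size, the iterates of $O$ contain at least as many separated unstable pieces as there are separated stable pieces in $A$. On the other hand, if the iterated leaves of $O$ are long, each unstable piece gives rise to many stable pieces. So they cannot all be long.

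\subsection{Set-up}

The set $A$ is stable by (V2). Fix $\delta \le r/2000$ such that
\begin{equation}\label{modulus}
D(a,a') \le r/100 \qquad \text{for all } a,a' \in A \text{ with } d(a,a') \le 20\delta.
\end{equation}

By the definition of $A$ there are an open saturated set $U$ with $\overline{U} \subset O$, and finitely many integers $k_j \ge 0$ and points $p_j \in U_j := f^{k_j}(U)$, such that every point of $A$ is within $\delta$ of some $p_j$. The $k_j$ can be taken as large as we wish, with the points $f^{-k_j}p_j$ in a fixed compact subset of $U$. Also, the largest distance from a point of $f^n(U)$ to $A$ tends to $0$. We may therefore assume that
\[W^u_{3\delta}(p_j) \cap X \subset U_j, \qquad U_j \text{ is within $\delta$ of $A$}.\]

The sets $\overline{U_j}$ are compact saturated subsets of $G(X)$. By (V3) there is $\epsilon_0 \le r/10$ such that two points of the same leaf of $\overline{U_j}$ at distance at most $\epsilon_0$ are on the same plaque. By (V2) there is $\epsilon \le \min(\delta,\epsilon_0/10)$ such that
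\begin{equation}\label{tube}
D(z,z') \le \epsilon_0/10 \qquad \text{for all } z,z' \in U_j \text{ with } d(z,z') \le 2\epsilon.
\end{equation}

We define two counting functions.
\begin{itemize}
\item Let $\sigma_n$ be the largest cardinality of a set $S \subset A$ contained in one stable leaf, whose points are at mutual stable distances at least $r$, and such that $f^n(S)$ has stable diameter at most $20\delta$.
\item Let $\nu_n$ be the largest cardinality of a set $E$ contained in one of the $U_j$ and in one unstable leaf, whose unstable diameter is at most $\epsilon$, and such that the points of $f^n(E)$ are at mutual unstable distances at least $r$.
\end{itemize}
Both are finite and at least $1$. Below, $C$ denotes constants which may depend on the choices made so far, but not on $n$ or on the integer $m$ of Lemma \ref{lower}.

\subsection{The two inequalities}

\begin{lemma}\label{upper}
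One has $\sigma_n \le C\nu_n$ for all $n \ge 0$.
\end{lemma}
\begin{proof}
Let $S$ realize $\sigma_n$. After discarding all but a fixed proportion of $S$, we may assume that all its points are within $\delta$ of the same $p_j$. For $a \in S$, a $(u,s,c)$-path from $p_j$ to $a$ gives points
\[x_a \in W^u_{3\delta}(p_j) \cap W^s_{3\delta}(c_a), \qquad c_a \in L_a.\]
Then $x_a \in X$, and so $x_a \in U_j$. Choose a center path $\alpha_a$ from $f^nc_a$ to $f^na$, parametrized with constant speed. Since the leaves of $A$ have bounded diameter, these paths can be taken of bounded length.

We claim that $a = a'$ whenever $f^nx_a$ and $f^nx_{a'}$ are at unstable distance at most $\delta$, and $\alpha_a$ and $\alpha_{a'}$ are uniformly within $\delta$ of each other.

Indeed, the first condition gives $d(f^kc_a,f^kc_{a'}) \le 7\delta$ for $0 \le k \le n$. So $D(f^kc_a,f^kc_{a'}) \le r/100$ at these times, by \eqref{modulus}. The second condition says that $(f^na,f^na')$ is obtained from $(f^nc_a,f^nc_{a'})$ by holonomy. Hence
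\[D_{-k}(f^na,f^na') \le r/100 \qquad \text{for } 0 \le k \le n.\]
If $a \neq a'$, there is a first $k \le n$ for which the stable distance between $f^{n-k}a$ and $f^{n-k}a'$ is at least $r$, and this distance is then at most $\lambda r$. Up to this $k$ no sliding is needed. So $D_{-k}(f^na,f^na') \ge r/2$ by Lemma \ref{firstorder}, and the claim follows.

By the Arzel\`a-Ascoli theorem, the paths of bounded length can be divided into finitely many sets of diameter at most $\delta$. So the claim shows that an unstable ball of radius $r$ contains $f^nx_a$ for at most $C$ values of $a$. We may therefore keep a fixed proportion of $S$ so that the points $f^nx_a$ are at mutual unstable distances at least $r$. Finally, we divide $W^u_{3\delta}(p_j)$ into boundedly many sets of diameter at most $\epsilon$, and keep the one which contains the most points $x_a$.
\end{proof}

\begin{lemma}\label{lower}
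Suppose that the smallest volume of a leaf of $f^n(U)$ tends to infinity with $n$. Then for every $m \ge 1$ one has $m\nu_n \le C\sigma_n$ for all large $n$.
\end{lemma}
\begin{proof}
Let $E \subset U_j$ realize $\nu_n$. For large $n$ and each $x \in E$, we can mark $m$ points of the leaf $f^n(L_x)$ which are at mutual intrinsic distances at least $1$, and at intrinsic distance at most $m$ from $f^nx$. We regard marks coming from different $x$ as distinct, so that there are $m\nu_n$ of them.

All marks are within $\delta$ of $A$. Hence there is $q \in A$ such that at least $m\nu_n/C$ marks are within $2\delta$ of $q$. Join each of these to $q$ by a $(c,u,s)$-path, and call the ends of the first two legs $f^nz$ and $f^nw$. Thus
\[z \in L_x \subset U_j, \qquad f^nw \in W^u_{6\delta}(f^nz) \cap W^s_{6\delta}(q) \subset X.\]
All the points $w$ lie on the same stable leaf.

\emph{We claim that, for large $n$, the points $w,w'$ coming from distinct marks are at stable distance at least $\epsilon$.}

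Suppose not, and let $x,z$ and $x',z'$ be the corresponding points. Then
\[d(z,z') \le 2\epsilon, \qquad d(f^kz,f^kz') \le 13\delta \quad \text{for } 0 \le k \le n.\]
Let $\alpha$ be a center path from $z$ to $x$ such that $f^n\alpha$ has length at most $m+1$.

By \eqref{tube} we have $\sep(\alpha,z') \le \epsilon_0/10 \le r/10$. For large $n$ we also have $\sep(f^n\alpha,f^nz') \le r/10$. Indeed, as $n \to \infty$ the paths $f^n\alpha$ have bounded length and accumulate on center paths in $A$, and the points $f^nz'$ accumulate on $A$, so this follows from \eqref{modulus} and (L3). Lemma \ref{persistence}, at scale $r/10$, now gives
\begin{equation}\label{alltimes}
\sep(f^k\alpha,f^kz') \le r/10 \qquad \text{for } 0 \le k \le n.
\end{equation}

The points $h_\alpha(z')$ and $x'$ lie on the same leaf of $U_j$. The first is within $\epsilon_0/5$ of $x$, and the second is within $\epsilon$ of $x$. By the choice of $\epsilon_0$ they are on the same plaque.

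We show by induction on $k \le n$ that
\[f^kx' \sim h_{f^k\alpha}(f^kz'), \qquad f^kx' \in W^u_{r/5}(f^kx).\]
This holds for $k = 0$. If it holds for $k < n$, the first relation passes to $k+1$ by (L2), and the unstable distance at time $k+1$ is at most $\lambda r/5$. By \eqref{alltimes} we have $e(f^{k+1}x,f^{k+1}x') \le r/10$. Lemma \ref{firstorder} then improves the unstable distance to $r/5$.

Taking $k = n$, the definition of $E$ gives $x = x'$. So the lift of $f^n\alpha$ through $f^nz'$ ends on the same plaque as $f^n\alpha$ itself. By (L1), applied to the reversed paths, the two also start on the same plaque. Thus $f^nz \sim f^nz'$, and the two marks are points of $f^n(L_x)$ at intrinsic distance less than $1$. So they coincide, and the claim is proved.

Each $w$ is a point of $X$ within $2\delta$ of $A$. By Lemma \ref{basin} there is $a_w \in A \cap W^s_{6\delta}(w)$. The points $a_w$ lie on one stable leaf, and $f^na_w \in W^s_{7\delta}(q)$. By the claim, a stable ball of radius $r$ contains $a_w$ for at most $C$ marks. So a fixed proportion of the $a_w$ form a set $S$ as in the definition of $\sigma_n$.
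\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{countingprop}]
If the hypothesis of Lemma \ref{lower} held, the last two lemmas would give $m\nu_n \le C\nu_n$ for every $m$ and all large $n$, which is absurd. Hence there is $K$ such that, for arbitrarily large $n$, the open set
\[B_n = \{x \in f^n(U) : \vol(x) < K\}\]
is non-empty. Here we use that $\vol|_X$ is continuous on $f^n(U) \subset G(X)$. We may assume that $\vol \le K$ on $A$.

The largest distance from a point of $f^n(U)$ to $A$ tends to $0$, and the set $\{\vol \le K\}$ is stable. So, by Lemmas \ref{basin} and \ref{distance}, for large $n$ each $x \in B_n$ lies in $W^s_{r/10}(a)$ for some $a \in A$ with $D(a,x) \le r$. By Lemma \ref{staysbounded} the forward iterates of $L_x$ have bounded volume. For any such $n$ with $B_n \neq \emptyset$, the set $f^{-n}(B_n) \subset O$ has the required properties.
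\end{proof}

\end{document}
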